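\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\PM}{\mathbb{P}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\ic}{\mathbf{IC}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The James conjecture fails in logarithmic weight}
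\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every large prime $p$, the James conjecture fails
in a $p$-block of a symmetric group of weight $O(\log p)$. Thus any
lower bound on $p$ which guarantees its conclusion is at least
exponential in the weight. We also show that, for almost all $p$, the
least dimension of a type $A$ Schubert variety with $p$-torsion has
order $\log p$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $p$ be a prime number and let $\lambda$ and $\mu$ be partitions of
$n$, with $\mu$ $p$-regular. The \emph{decomposition number}
\[
d_{\lambda\mu} = [S^\lambda : D^\mu]
\]
is the multiplicity of a simple module in a Specht module for the
symmetric group $S_n$ over $\FM_p$. One defines $d^\zeta_{\lambda\mu}$
in the same way for the Hecke algebra of $S_n$ at a primitive complex
$p$-th root of unity $\zeta$. The latter numbers are values of
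parabolic Kazhdan--Lusztig polynomials, and one always has
$d_{\lambda\mu} \ge d^\zeta_{\lambda\mu}$. We say that a block of
$\FM_pS_n$ is \emph{exceptional} if this inequality is strict for some
$\lambda$ and $\mu$ belonging to it.

The basic measure of the complexity of a block is its \emph{weight},
the number of rim $p$-hooks which must be removed from any of its
partitions to reach the $p$-core. James \cite{James} conjectured that
there are no exceptional blocks when $n < p^2$. The usual block form
of the conjecture says that there are none of weight $w < p$. This is
true for $w \le 4$ (see Fayers \cite{Fayers}).

Williamson \cite{W1} showed that the conjecture is false. He obtains
exceptional blocks of weight at most $\binom N2$ from torsion in the
intersection cohomology of Schubert varieties for $GL_N$, and the
appendix to \cite{W1}, by Kontorovich, McNamara and Williamson,
provides torsion primes exponential in $N$. Thus $p$ can be as large
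as $\exp(c\sqrt w)$. This leaves the problem of finding how large $p$
must be, in terms of $w$, for the conclusion of the conjecture to
hold. In particular one may ask whether some subexponential bound
suffices.

Our main result is that none does, and that every large prime is a
witness:

\begin{theorem}
\label{thm:main}
There is a constant $C$ such that, for every sufficiently large prime
$p$, some symmetric group $S_n$ with $n \le Cp(\log p)^3$ has an
exceptional $p$-block of weight at most $C\log p$.
\end{theorem}

For large $p$ these blocks lie in the range of both forms of the
conjecture. Applying Bertrand's postulate, we deduce:

\begin{corollary}
\label{cor:bound}
There is a constant $c > 0$ with the following property. If $f$ is a
non-decreasing function such that no $p$-block of weight $w$ is
exceptional when $p > f(w)$, then $f(w) \ge e^{cw}$ for all large $w$.
\end{corollary}

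The blocks come from a more economical passage from geometry to
partitions. Let us say that a variety $Y$ \emph{has $p$-torsion} if
some stalk or costalk of its intersection cohomology complex
$\ic(Y,\ZM_p)$ has torsion in its cohomology. For $x \le y$ in $S_N$,
let $U_{x,y}$ be the union of the Bruhat cells in $GL_N/B$ indexed by
the interval $[x,y]$. It is open in the Schubert variety $X_y$. Given
a Young diagram $\Phi \subset \{1,\dots,N\}^2$, we say that $x$
\emph{avoids} $\Phi$ if $(x(j),j) \notin \Phi$ for all $j$.

\begin{theorem}
\label{thm:transfer}
Suppose that $x \in S_N$ avoids $\Phi$, that $U_{x,y}$ has $p$-torsion
for some $y \ge x$, and that $p > N + |\Phi|$. Then some $S_n$ with
$n \le pN(N+|\Phi|)$ has an exceptional $p$-block of weight
\[
\binom N2 - |\Phi|.
\]
\end{theorem}

When $\Phi$ is empty this is in essence the passage used in \cite{W1},
which goes back to Soergel \cite{So3}. We will find exponentially
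large torsion at a permutation which avoids a staircase with
$\binom{N-5}{2}$ boxes. The quadratic terms then cancel.

The same torsion has a consequence for Schubert varieties, and here we
can show that the logarithm is the correct order of growth. Let
$\delta(p)$ be the least dimension of a Schubert variety with
$p$-torsion in any of the flag varieties $GL_N/B$.

\begin{theorem}
\label{thm:schubert}
There are constants $c, C > 0$ such that:
\begin{enumerate}
\item the $5a$-dimensional Schubert variety indexed by the permutation
\[
(a+1,\ a+2,\ \dots,\ a+5,\ 1,\ 2,\ \dots,\ a)
\]
has $p$-torsion for every prime $p$ with $C\log p \le a$;
\item for every $X \ge 2$, at most $\sqrt X$ primes $p \le X$ satisfy
$\delta(p) \le c\log p$.
\end{enumerate}
In particular, $\delta(p)$ has order $\log p$ on a set of primes of
density one.
\end{theorem}

We do not prove the analogue of (2) for weights of blocks. So we do
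not claim that the exponential in Corollary \ref{cor:bound} is best
possible.

The proof has three ingredients. The first is the realisation of a
number from Schubert calculus as the self-intersection of a smooth
fibre of a Bott--Samelson map. This idea is due to Williamson
\cite{W1,W2}. We need a one-sided version of his construction, in
which we also allow Euler classes of bundles of higher rank. The
second is to make this number divisible by a given prime. As in
\cite{W1} the numbers are entries of products of $2 \times 2$
matrices, and we control them using Selberg's theorem on expansion.
The third is Theorem \ref{thm:transfer}. We draw a permutation matrix
on an abacus and fill $\Phi$ with additional beads. This lowers the
weight, but leaves the singularity unchanged, because it is an
interval pattern embedding in the sense of Woo and Yong \cite{WY}. The
character formula of Riche and Williamson \cite{RW} then gives the
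decomposition numbers.

Some explicit blocks are listed in Section \ref{sec:examples}.

\section{Notation}

Varieties are defined over $\CM$, and sheaves are taken in the
analytic topology. We write $B$ and $B^-$ for the upper and lower
triangular subgroups of a general linear group, $\ell$ for the length
function of a Coxeter group, and $\le$ for the Bruhat order. A
permutation $x \in S_N$ is identified with the flag whose $i$-th
member is spanned by $e_{x(1)},\dots,e_{x(i)}$, and $w_0$ is the
longest element of $S_N$. The box $(i,j)$ lies in row $i$ and column
$j$. A Young diagram containing $(i_0,j_0)$ contains every $(i,j)$
with $1 \le i \le i_0$ and $1 \le j \le j_0$. All implied constants
are absolute.

\section{Parity sheaves and torsion}
\label{sec:parity}

In this section we work on a finite or affine flag variety, with
Bruhat cells $C_z$ and Schubert varieties $X_z$. We put
$U_{x,y} = \bigcup_{x \le z \le y} C_z$ as above.

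We recall the following facts from \cite[Sections 2 and 4.1]{JMW}.
For $k = \FM_p$, $\ZM_p$ or $\QM_p$ there is a unique indecomposable
parity complex $\EC_y(k)$ supported on $X_y$ and extending the
constant sheaf on $C_y$ shifted by $\ell(y)$. Its restriction to
$U_{x,y}$ is characterised in the same way. Every parity complex is a
direct sum of shifts of the $\EC_y(k)$, with uniquely determined
multiplicities. Pull-back and push-forward along projections between
partial flag varieties preserve parity complexes. Finally,
$\EC_y(\ZM_p)$ reduces modulo $p$ to $\EC_y(\FM_p)$, and
$\EC_y(\QM_p) = \ic(X_y,\QM_p)$.

Let $m_{z,y}$ be the total multiplicity of the shifts of
$\ic(X_z,\QM_p)$ in $\EC_y(\ZM_p) \otimes \QM_p$. Thus $m_{y,y} = 1$,
and $m_{z,y} = 0$ unless $z \le y$. The following lemma is standard.

\begin{lemma}
\label{lem:torsion}
The variety $U_{x,y}$ has $p$-torsion if and only if $m_{z,y} \ne 0$
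for some $z$ with $x \le z < y$.
\end{lemma}

\begin{proof}
Put $U = U_{x,y}$ and $\EC = \EC_y(\ZM_p)|_U$. The stalks and costalks
of $\EC$ are free. If all the $m_{z,y}$ in question vanish, then they
are concentrated in the same degrees as those of $\ic(U,\QM_p)$. Hence
$\EC = \ic(U,\ZM_p)$, and there is no torsion. Conversely, if the
stalks and costalks of $\ic(U,\ZM_p)$ are free, then it is a parity
complex, since $\ic(U,\QM_p)$ is one. It is indecomposable, and so
equals $\EC$. Therefore $\EC \otimes \QM_p = \ic(U,\QM_p)$.
\end{proof}

In a finite flag variety we also consider the slice
\[
R_{x,y} = (B^-xB/B) \cap X_y .
\]
It is irreducible of dimension $\ell(y) - \ell(x)$, and it meets $C_z$
exactly when $x \le z \le y$. The point $x$ has an open neighbourhood
in $U_{x,y}$ isomorphic to $C_x \times R_{x,y}$, and the
$B$-translates of this neighbourhood cover $U_{x,y}$. Hence
\begin{equation}
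\label{eq:slice}
\text{$U_{x,y}$ has $p$-torsion} \Longleftrightarrow
\text{$R_{x,y}$ has $p$-torsion.}
\end{equation}

We will detect torsion by means of the following special case of the
theory of intersection forms.

\begin{lemma}
\label{lem:form}
Let $Z$ be a smooth connected projective $B$-variety and let
$\pi : Z \to GL_N/B$ be an equivariant map such that
$\pi_*\underline{\ZM}_p$ is a parity complex. Suppose that the reduced
fibre $Y = \pi^{-1}(x)$ is smooth and connected of dimension $d$,
where $\dim Z = \ell(x) + 2d$. If the integer
\[
e = \int_Y c_d(N_{Y/Z})
\]
is non-zero and divisible by $p$, then $m_{x,y} \ne 0$ for some
$y > x$.
\end{lemma}

\begin{proof}
Put $Z' = \pi^{-1}(B^-xB/B)$. By equivariance, a neighbourhood of $Y$
in $Z$ is isomorphic to $C_x \times Z'$. So $Z'$ is smooth of
dimension $2d$, and $e$ is the self-intersection number of $Y$ in
$Z'$. For a field $k$, the multiplicity of the unshifted sheaf
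$\EC_x(k)$ in $\pi_*\underline k[\dim Z]$ is the rank of the
intersection form on $H_{2d}(Y,k)$ defined by the embedding in $Z'$
\cite[Section 3]{JMW}. This form is the $1 \times 1$ matrix $(e)$. The
multiplicity is therefore $0$ over $\FM_p$ and $1$ over $\QM_p$.

It follows that $\ic(X_x,\QM_p)$ occurs in
$\EC_y(\ZM_p)[i] \otimes \QM_p$ for some pair $(y,i) \ne (x,0)$. This
forces $y > x$.
\end{proof}

\section{Euler classes}
\label{sec:euler}

For $K \subset \{1,2,3,4\}$, let $\Fl_K$ be the variety of partial
flags in $\CM^5$ with one member of each dimension $k \in K$, and let
$\SC_k$ be the tautological bundle of rank $k$. In particular
$\Fl_\emptyset$ is a point.

\begin{definition}
A \emph{program} is a finite sequence of moves, which starts and ends
with $K = \emptyset$. There are three kinds of move, and each acts on
$H^\bullet(\Fl_K,\ZM)$:
\begin{enumerate}
\item \emph{add} an element to $K$, and pull back;
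\item \emph{remove} an element from $K$, and push forward;
\item if $K \ne \emptyset$, make a \emph{mark}: keep $K$, and multiply
by $c_k(\SC_k^*)$, where $k = \min K$.
\end{enumerate}
The \emph{cost} of a program is its number of marks. Its \emph{value}
is the image of $1 \in H^\bullet(\Fl_\emptyset,\ZM) = \ZM$.
\end{definition}

For $a \ge 1$, let $x_a \in S_{a+5}$ be the longest element of
$S_a \times S_5$. Thus $x_a(j) = a+1-j$ for $j \le a$.

\begin{proposition}
\label{prop:program}
Suppose that there is a program of cost $a$ whose value is a non-zero
multiple of $p$. Then $m_{x_a,y} \ne 0$ for some $y > x_a$ in
$S_{a+5}$.
\end{proposition}

\begin{proof}
We first write the value as an integral. Consider sequences of partial
flags in $\CM^5$ which follow the program: when $k$ is added we choose
a subspace of dimension $k$ compatible with the current flag, when $k$
is removed we forget that subspace, and at a mark we do nothing. These
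sequences form an iterated Grassmann bundle $Y$, of dimension $d$,
say. Let $k_j$ be the value of $\min K$ at the $j$-th mark, and let
$\SC^{(j)}$ be the bundle on $Y$ given by the subspace of dimension
$k_j$ present at that moment. By base change and the projection
formula, the value of the program is
\begin{equation}
\label{eq:value}
\int_Y \prod_{j=1}^a c_{k_j}\bigl((\SC^{(j)})^*\bigr).
\end{equation}
As this is non-zero, we have $d = k_1 + \dots + k_a$.

Now put $N = a+5$. We run the same program on partial flags in $\CM^N$
consisting of $V_1 \subset \dots \subset V_a$ together with
$V_{a+k}$ for $k \in K$. Set $V_0 = 0$ and
\[
E_i = \langle e_1,\dots,e_i \rangle, \qquad
F_i = \langle e_{a+1-i},\dots,e_a \rangle \qquad (0 \le i \le a).
\]
We start with $V_i = E_i$. Adding or removing $k$ means choosing or
forgetting $V_{a+k}$. At the $j$-th mark we replace the subspaces
\[
V_a,\ V_{a-1},\ \dots,\ V_j
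\]
in this order, each by an arbitrary subspace of the same dimension
compatible with the rest of the current flag. At the end of the
program we choose a completion to a full flag. Let $Z$ be the variety
of all such sequences of choices, and let $\pi : Z \to GL_N/B$ record
the final flag.

Again $Z$ is an iterated Grassmann bundle, and $\pi$ is
$B$-equivariant. The complex $\pi_*\underline{\ZM}_p$ is obtained from
a skyscraper sheaf at a $B$-fixed point by pulling and pushing between
partial flag varieties. Hence it is a parity complex. The $j$-th mark
contributes one fibre $\PM^{k_j}$ and $a-j$ fibres $\PM^1$, so that
\[
\dim Z = d + \sum_{j=1}^a (k_j + a - j) + \binom 52
= 2d + \ell(x_a).
\]

We now determine the fibre over $x_a$. At a point of this fibre the
final flag has $V_i = F_i$ for $i \le a$. We claim that after the
$j$-th mark
\begin{equation}
\label{eq:forced}
V_i = F_j + E_{i-j} \qquad \text{for } j \le i \le a.
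\end{equation}
For $j = 0$ this describes the initial flag. Let $j \ge 1$, and write
$V_i$ and $V_i'$ for the subspaces before and after the $j$-th mark.
No later move changes $V'_j$, and so $V_j' = F_j$. For
$j \le i \le a$, the subspace $V_i'$ contains $V_j'$. It also contains
$V_{i-1}$, which equals $F_{j-1} + E_{i-j}$ by induction. Since
$F_j + E_{i-j}$ has dimension $i$, the claim follows.

Thus all subspaces of dimension at most $a$ are determined, and
$V_a = E_a$ at all times. The remaining choices are those of a
sequence of partial flags in $\CM^N/E_a$ following the program.
Conversely, any such sequence, together with \eqref{eq:forced}, gives
a point of the fibre. So the reduced fibre is $Y$.

The bundle $T_Z|_Y$ is filtered by the relative tangent bundles of the
successive choices. Those which come from adding an element to $K$
are the corresponding pieces of $T_Y$. Replacing $V_a$ at the $j$-th
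mark contributes
\[
\mathrm{Hom}(E_a/V_{a-1},\ V_{a+k_j}/E_a) \cong \SC^{(j)},
\]
because $V_{a-1}$ is constant on $Y$. The other replacements and the
final completion involve only constant subspaces, and contribute
trivial bundles. Hence $c(N_{Y/Z}) = \prod_j c(\SC^{(j)})$, and
$\int_Y c_d(N_{Y/Z})$ is $(-1)^d$ times \eqref{eq:value}. We conclude
by Lemma \ref{lem:form}.
\end{proof}

\section{Schubert calculus and expansion}
\label{sec:calculus}

Let $\Gr_2$ and $\Gr_3$ be the Grassmannians of lines and of planes in
$\PM^4$. On each of them we write $\sigma_\nu$ for the Schur
polynomial $s_\nu$ in the Chern roots of the dual tautological bundle.
On each, $H^4$ has the basis $(\sigma_2,\sigma_{11})$, and matrices
will act on column vectors with respect to these bases.

\begin{lemma}
\label{lem:matrices}
The endomorphisms
\[
P = \begin{pmatrix} 1 & 1 \\ 1 & 0 \end{pmatrix}, \qquad
Q = \begin{pmatrix} 0 & 1 \\ 1 & 1 \end{pmatrix}, \qquad
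I = \begin{pmatrix} 1 & 0 \\ 0 & 1 \end{pmatrix}
\]
of $H^4(\Gr_2,\ZM)$ are given by sequences of moves from $K = \{2\}$
to itself with $7$, $3$ and $1$ marks respectively.
\end{lemma}

\begin{proof}
Pulling back to $\Fl_{\{2,3\}}$ and pushing forward gives maps
\[
\phi : H^8(\Gr_2) \to H^4(\Gr_3), \qquad
\psi : H^8(\Gr_3) \to H^4(\Gr_2),
\]
which need no marks. We have
\[
\phi(\sigma_{31}) = \sigma_2, \quad
\phi(\sigma_{22}) = \sigma_{11}, \qquad
\psi(\sigma_{22}) = \sigma_2, \quad
\psi(\sigma_{211}) = \sigma_{11}.
\]
Indeed, the four classes of degree $8$ are represented by the lines
through a point in a hyperplane, the lines in a plane, the planes
containing a line, and the planes through a point in a hyperplane.
Their inverse images map birationally onto, respectively, the planes
through the point, the planes meeting the plane in at least a line,
the lines meeting the line, and the lines in the hyperplane.

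On $\Gr_k$, the effect of adding $1$, making $k-1+i$ marks and
removing $1$ is multiplication by $\sigma_i$, by the projective bundle
formula. So multiplication by $\sigma_2$ needs three marks on $\Gr_2$
and four on $\Gr_3$. Taking $k = 2$ and $i = 0$ gives $I$ with one
mark. Multiplication by $\sigma_{11}$ on $\Gr_2$ is a single mark. On
$\Gr_3$ we obtain it by adding $2$, making two marks and removing $2$,
since $\phi(\sigma_{11}^2) = \phi(\sigma_{22}) = \sigma_{11}$.

Pieri's rule gives the following products:
\[
\begin{array}{c|ccc}
 & \sigma_2^2 & \sigma_2\sigma_{11} & \sigma_{11}^2 \\
\hline
\Gr_2 & \sigma_{31} + \sigma_{22} & \sigma_{31} & \sigma_{22} \\
\Gr_3 & \sigma_{22} & \sigma_{211} & \sigma_{22} + \sigma_{211}
\end{array}
\]
Hence $\phi \circ \sigma_2$ and $\psi \circ \sigma_{11}$ have matrices
$P$ and $Q$, while $\phi \circ \sigma_{11}$ and $\psi \circ \sigma_2$
have matrix $I$. So $\psi \circ \sigma_2 \circ \phi \circ \sigma_2$
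gives $P$ with $4+3$ marks, and
$\psi \circ \sigma_{11} \circ \phi \circ \sigma_{11}$ gives $Q$ with
$2+1$ marks.
\end{proof}

\begin{lemma}
\label{lem:entry}
Let $M$ be a product of $i$ copies of $P$ and $j$ copies of $Q$, in
any order. For every $a \ge 7i + 3j + 3$ there is a program of cost
$a$ whose value is the lower right entry of $M$.
\end{lemma}

\begin{proof}
Add $2$ and make a mark, which produces $\sigma_{11}$ on $\Gr_2$.
Apply $M$, and then apply $I$ as often as is needed to adjust the
cost. Finally make two marks and remove $2$. This last step extracts
the coefficient of $\sigma_{11}$, because $\int \sigma_{11}^3 = 1$ and
$\int \sigma_2\sigma_{11}^2 = 0$ on $\Gr_2$.
\end{proof}

\begin{proposition}
\label{prop:every}
There is a constant $C_0$ such that, for every prime $p$ and every
integer $a \ge C_0\log p$, we have $m_{x_a,y} \ne 0$ for some
$y > x_a$.
\end{proposition}

\begin{proof}
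By Proposition \ref{prop:program} and Lemma \ref{lem:entry}, it is
enough to find a product of $O(\log p)$ factors $P$ and $Q$ whose
lower right entry is a non-zero multiple of $p$. For $p = 2$ we take
$Q^2$. Suppose that $p$ is odd, and put
\[
g = PQ = \begin{pmatrix} 1 & 2 \\ 0 & 1 \end{pmatrix}, \qquad
h = QP = \begin{pmatrix} 1 & 0 \\ 2 & 1 \end{pmatrix}.
\]
These matrices generate a subgroup of finite index in $SL_2(\ZM)$,
which maps onto $\Gamma = SL_2(\FM_p)$. By Selberg's theorem
\cite{Selberg}, the resulting Cayley graphs are expanders
\cite[Sections 4.3 and 4.4]{Lubotzky}. That is, there is an $\eta > 0$,
independent of $p$, such that
\[
\max\bigl(|gA \setminus A|,\ |hA \setminus A|\bigr) \ge \eta|A|
\qquad \text{for all } A \subset \Gamma \text{ with }
|A| \le |\Gamma|/2.
\]
(The inverses of the generators are not needed here, since
$|g^{-1}A \setminus A| = |gA \setminus A|$, and likewise for $h$.)

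Let $A_k \subset \Gamma$ be the set of products of at most $k$ factors
$g$ and $h$. Then $|A_{k+1}| \ge (1+\eta)|A_k|$ as long as
$|A_k| \le |\Gamma|/2$. So $|A_k| > |\Gamma|/2$ for some
$k = O(\log p)$, and then $A_{2k} = A_kA_k = \Gamma$. In particular,
some product of at most $2k$ factors is congruent to
$\left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right)$
modulo $p$. Its lower right entry is divisible by $p$. It is also
positive, as are the diagonal entries of any product of copies of $g$
and $h$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:transfer}}
\label{sec:proof}

We begin by recalling the character formulas. Fix $m < p$ and put
$\rho = (m-1,\dots,1,0)$. The hyperplanes $\xi_k - \xi_l \in p\ZM$ cut
$\RM^m/\RM(1,\dots,1)$ into alcoves. The group $\Wa$ generated by the
reflections in them acts simply transitively on the alcoves. We regard
it as a Coxeter group by means of the fundamental alcove
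\[
\Delta = \{\xi_1 > \dots > \xi_m > \xi_1 - p\}.
\]
Let $\Wa^+$ be the set of $z \in \Wa$ such that $z\Delta$ is dominant,
or equivalently such that $z$ is minimal in $S_mz$. For
$z,z' \in \Wa^+$, let $n_{z,z'}$ be the value at $1$ of the
antispherical Kazhdan--Lusztig polynomial. We have $n_{z,z'} \ge 0$
and $n_{z,z} = 1$.

Given a partition $\lambda$ with at most $m$ parts, let
$\omega(\lambda) \in \Wa^+$ be the element whose alcove contains
$\lambda + \rho + \varepsilon\rho$ for small $\varepsilon > 0$. It is
the longest element whose alcove has $\lambda + \rho$ in its closure.
Note that $\lambda$ is $p$-regular, because $m < p$. Suppose that
$\lambda$ and $\mu$ are two such partitions of the same integer, and
that $\lambda + \rho$ and $\mu + \rho$ are conjugate under $\Wa$. Then
\begin{equation}
\label{eq:characters}
d^\zeta_{\lambda\mu} = n_{\omega(\lambda),\omega(\mu)}, \qquad
d_{\lambda\mu} = \sum_{z \in \Wa^+}
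n_{\omega(\lambda),z}\, m_{z,\omega(\mu)},
\end{equation}
where $m_{z,\omega(\mu)}$ is computed on the affine flag variety.
Indeed, both decomposition numbers are multiplicities of the Weyl
module of highest weight $\lambda$ in the indecomposable tilting
module of highest weight $\mu$, for the quantum and the algebraic
group respectively \cite[Chapter 4]{Donkin}. The first formula is then
due to Soergel \cite{So1,So2}. The second is the formula of Riche and
Williamson \cite[Theorem 8.9]{RW}, with the $p$-canonical basis
expanded in the Kazhdan--Lusztig basis. Both formulas include singular
weights.

From now on $\Phi$, $x$, $y$ and $p$ are as in Theorem
\ref{thm:transfer}, and $m = N + |\Phi|$. Every $z \ge x$ avoids
$\Phi$, because the numbers $\#\{j \le j_0 : z(j) \le i_0\}$ weakly
decrease as $z$ goes up in the Bruhat order. To such a $z$ we attach
the set of $m$ \emph{beads}
\[
\Phi \cup \{(z(j),j) : 1 \le j \le N\}.
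\]
We call the beads in $\Phi$ \emph{fixed} and the others
\emph{movable}. To the bead $(i,j)$ we assign the number
$p(i-1) + N - j$. These numbers are distinct and non-negative. Listed
in decreasing order, they form $\lambda_z + \rho$ for a partition
$\lambda_z$ with at most $m$ parts.

\begin{lemma}
\label{lem:weight}
The $\lambda_z$ are partitions of one integer $n \le pNm$, and they
lie in one block, of weight $\binom N2 - |\Phi|$.
\end{lemma}

\begin{proof}
The beads form an abacus display of $\lambda_z$ with $p$ runners, in
which column $j$ is the runner $N-j$ (see \cite[Section 2.7]{JK}). The
number of beads in each row and in each column is independent of $z$.
Hence so are $|\lambda_z|$ and the $p$-core. Each bead has number less
than $pN$, which gives the bound on $n$.

The weight counts the pairs consisting of a bead and an empty position
above it in the same column. Fixed beads contribute nothing. There are
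$z(j) - 1$ positions above the movable bead in column $j$, and all the
fixed beads of this column are among them. So the weight is
$\sum_j (z(j)-1) - |\Phi|$.
\end{proof}

We order the beads in two ways. In the \emph{row order} we compare
first by increasing $i$ and then by increasing $j$. In the
\emph{column order} we compare first by increasing $j$ and then by
decreasing $i$. Define $\tilde z \in S_m$ by letting $\tilde z(t)$ be
the position in the row order of the $t$-th bead in the column order.

The movable bead is last in its row and first in its column.
Consequently there are sequences $s_1 < \dots < s_N$ and
$t_1 < \dots < t_N$, independent of $z$, such that
\begin{equation}
\label{eq:pattern}
\tilde z(t_j) = s_{z(j)},
\end{equation}
and the remaining values of $\tilde z$ are independent of $z$.

\begin{lemma}
\label{lem:length}
The difference $\ell(\tilde z) - \ell(z)$ is the same for all
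$z \ge x$.
\end{lemma}

\begin{proof}
The length of $\tilde z$ is the number of pairs of beads on which the
two orders disagree. Pairs of movable beads contribute $\ell(z)$, and
pairs of fixed beads contribute a constant. Let $(i_0,j_0)$ be a fixed
bead. A movable bead $(i,j)$ precedes it in the row order if and only
if $i < i_0$, and in the column order if and only if $j \le j_0$. It
cannot do both, as $z$ avoids $\Phi$. So the orders disagree for
exactly $(i_0 - 1) + j_0$ movable beads.
\end{proof}

The next lemma is now an instance of \cite{WY}. We include the short
proof, which follows Woo \cite{Woo}.

\begin{lemma}
\label{lem:pattern}
We have $R_{x,y} \cong R_{\tilde x,\tilde y}$, and every element of
$[\tilde x,\tilde y]$ is of the form $\tilde z$ with $z \in [x,y]$.
\end{lemma}

\begin{proof}
Use \eqref{eq:pattern}, with the same remaining values, to define
$\tilde z$ for all $z \in S_N$. Embed $GL_N$ in $GL_m$ by letting it
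act on $e_{s_1},\dots,e_{s_N}$ and fix the other basis vectors. The
stabiliser in $GL_N$ of the flag attached to the identity of $S_N$ is
the upper triangular subgroup. We obtain a closed embedding
$\iota : GL_N/B \to GL_m/B$ with $\iota(z) = \tilde z$. It sends the
Bruhat cell and the opposite Bruhat cell of $z$ into those of
$\tilde z$. Therefore
\[
\iota(R_{x,y}) = \iota(X_y) \cap (B^-\tilde xB/B)
\]
is a closed subvariety of $R_{\tilde x,\tilde y}$. The latter is
irreducible, and the two have the same dimension by Lemma
\ref{lem:length}. So they are equal. The second assertion follows by
asking which Bruhat cells meet $R_{\tilde x,\tilde y}$.
\end{proof}

\begin{lemma}
\label{lem:alcove}
There are a standard parabolic subgroup $W' \cong S_m$ of $\Wa$ and an
element $u$, minimal in $uW'$, such that
$\omega(\lambda_z) = u\tilde z$ for all $z \ge x$. Moreover the points
$\lambda_z + \rho$ are conjugate under $\Wa$.
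\end{lemma}

\begin{proof}
Number the beads $(i_k,j_k)$, $1 \le k \le m$, in the order in which
they occur in $\lambda_z + \rho$, that is, by decreasing $i$ and then
by increasing $j$. The vector $\kappa$ with $\kappa_k = i_k - 1$ is
independent of $z$. We use the coordinates $r_k = \xi_k - p\kappa_k$
centred at $p\kappa$. The stabiliser of $p\kappa$ in $\Wa$ is the
group of permutations of these coordinates. At $\lambda_z + \rho$ we
have $r_k = N - j_k$, and changing $z$ only permutes these numbers.
This proves the last assertion.

The alcoves with vertex $p\kappa$ correspond to the total orderings of
the $r_k$. They are indexed by a coset $uW'$ as in the statement,
where $u\Delta$ is the one lying on the same side as $\Delta$ of every
hyperplane through $p\kappa$. So on $u\Delta$ we have $r_k > r_l$ if
and only if either $\kappa_k < \kappa_l$, or $\kappa_k = \kappa_l$ and
$k < l$. In other words, the $r_k$ decrease along the row order.

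At $\lambda_z + \rho + \varepsilon\rho$ we have
$r_k = N - j_k + \varepsilon(m-k)$. These numbers lie in $[0,p)$, so
the alcove containing this point has $p\kappa$ as a vertex. They
decrease along the column order. Thus, if the coordinates are
relabelled by the row order, the two alcoves are given by
\[
r_1 > \dots > r_m \qquad \text{and} \qquad
r_{\tilde z(1)} > \dots > r_{\tilde z(m)}.
\]
This says that $\omega(\lambda_z) = u\tilde z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
By \eqref{eq:slice} and Lemma \ref{lem:pattern}, the variety
$U_{\tilde x,\tilde y}$ has $p$-torsion. Project the affine flag
variety to the partial flag variety of type $W'$. Over the cell of $u$
this map is a trivial fibration with fibre $GL_m/B$, compatibly with
the Bruhat cells. As the projection $\Wa \to \Wa/W'$ preserves the
order, we obtain
\[
[u\tilde x,u\tilde y] = u\,[\tilde x,\tilde y], \qquad
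U_{u\tilde x,u\tilde y} \cong C_u \times U_{\tilde x,\tilde y}.
\]
So $U_{u\tilde x,u\tilde y}$ has $p$-torsion. By Lemmas
\ref{lem:torsion} and \ref{lem:pattern}, there is a $z$ with
$x \le z < y$ and $m_{u\tilde z,u\tilde y} \ne 0$.

Put $\lambda = \lambda_z$ and $\mu = \lambda_y$. By Lemma
\ref{lem:alcove}, the elements $u\tilde z = \omega(\lambda)$ and
$u\tilde y = \omega(\mu)$ are distinct members of $\Wa^+$. Keeping
only the two corresponding terms of the sum in \eqref{eq:characters},
we find
\[
d_{\lambda\mu} \ge d^\zeta_{\lambda\mu} + m_{u\tilde z,u\tilde y}
> d^\zeta_{\lambda\mu}.
\]
Hence the block of Lemma \ref{lem:weight} is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $a = \lceil C_0\log p \rceil$ and $N = a+5$. By Proposition
\ref{prop:every} and Lemma \ref{lem:torsion}, some $U_{x_a,y}$ has
$p$-torsion. The permutation $x_a$ avoids the staircase
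\[
\Phi = \{(i,j) : i + j \le a\},
\]
which has $\binom a2$ boxes. Since $N + |\Phi| = O((\log p)^2)$,
Theorem \ref{thm:transfer} applies for all large $p$. It gives an
exceptional block with $n = O(p(\log p)^3)$, of weight
\[
\binom{a+5}{2} - \binom a2 = 5a + 10. \qedhere
\]
\end{proof}

\section{The case of Schubert varieties}
\label{sec:schubert}

In this section we prove Theorem \ref{thm:schubert}. The cell of $x_a$
has codimension $5a$ in the flag variety, and we exchange codimension
and dimension by modular Koszul duality. For $GL_N$ and any prime $p$,
Achar and Riche \cite[Theorem 2.6]{AR} show that $m_{x,y}$ equals the
composition multiplicity
\begin{equation}
\label{eq:koszul}
\bigl[\ic(X_{x^{-1}w_0},\ZM_p) \otimes^L \FM_p :
\ic(X_{y^{-1}w_0},\FM_p)\bigr].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:schubert}(1)]
The permutation in the statement is $v = x_a^{-1}w_0$. If
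$a \ge C_0\log p$ then $\ic(X_v,\ZM_p) \otimes^L \FM_p$ is not simple,
by Proposition \ref{prop:every} and \eqref{eq:koszul}. If the stalks
and costalks of $\ic(X_v,\ZM_p)$ were free, this reduction would
satisfy the degree conditions which characterise $\ic(X_v,\FM_p)$. So
$X_v$ has $p$-torsion.
\end{proof}

The lower bound is obtained by counting.

\begin{proposition}
\label{prop:count}
There is a constant $L > 1$ such that, for every $d \ge 1$, at most
$L^d$ primes satisfy $\delta(p) \le d$.
\end{proposition}

\begin{proof}
A permutation of length at most $d$ involves at most $d$ simple
reflections. Shrinking the gaps in its support does not change its
Schubert variety, so we need only consider $y \in S_{2d}$ with
$\ell(y) \le d$. Counting Lehmer codes shows that there are at most
$\binom{3d}{d} \le 8^d$ of these.

Fix such a $y$, and let $\pi : Z \to X_y$ be a Bott--Samelson
resolution. By \cite{Demazure}, the ring $H = H^\bullet(Z,\ZM)$ has a
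basis consisting of the squarefree monomials in classes
$\theta_1,\dots,\theta_{\ell(y)}$, which satisfy
\[
\theta_j^2 = \theta_j\sum_{k<j} c_{jk}\theta_k, \qquad |c_{jk}| \le 2.
\]
The Chern roots of the tautological flag are combinations of the
$\theta_j$ with coefficients $0$ and $\pm 1$. By induction,
multiplication by $\theta_j$ has $\ell^1$-operator norm at most $3^j$.
So the Chern roots act by matrices of size at most $2^d$, with entries
of absolute value at most $6^d$.

For a field $k$, let $A_k$ be the algebra of degree-preserving
endomorphisms of $H \otimes k$ which commute with these matrices. It
is cut out by linear equations in at most $4^d$ unknowns. By Cramer's
rule, $A_\QM$ has a basis of integer matrices $b_i$ with entries of
size $\exp O(d4^d)$. Let $D$ be a non-zero minor of maximal size of
the matrix $(\tr(b_ib_j))$. Then $\log|D| = O(d16^d)$, and so $D$ has
$O(d16^d)$ prime factors. It remains to show that $X_y$ has no
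$p$-torsion if $p > 2d$ and $p \nmid D$.

As $p$ exceeds the Coxeter number, Soergel's theorem \cite{So3}
identifies $A_k$ with $\mathrm{End}(\pi_*\underline k)$ for
$k = \FM_p$ and for $k = \QM_p$. Hence $\dim A_k/\rad A_k$ is the sum
of the squares of the multiplicities of the complexes $\EC_z(k)[i]$ in
$\pi_*\underline k$. In characteristic zero this dimension is the rank
of the trace form. In characteristic $p$ it is at least the rank of
the trace form, which vanishes on the radical. Since $p \nmid D$, the
sum of squares is at least as large over $\FM_p$ as over $\QM_p$.

On the other hand, the multiplicities over $\FM_p$ are those over
$\ZM_p$, and each is at most the corresponding multiplicity over
$\QM_p$. So all the multiplicities agree. It follows that no
indecomposable summand of $\pi_*\underline{\ZM}_p$ decomposes over
$\QM_p$. In particular $m_{z,y} = 0$ for all $z < y$, and Lemma
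\ref{lem:torsion} shows that $X_y$ has no $p$-torsion.
\end{proof}

Part (2) of Theorem \ref{thm:schubert} follows, with
$c = 1/(2\log L)$.

\section{Some explicit blocks}
\label{sec:examples}

Expansion was needed only in order to reach every prime. Any
particular word in $P$ and $Q$ gives explicit numbers. As in
\cite{W1}, the simplest choice leads to the Fibonacci numbers $f_r$,
where $f_1 = f_2 = 1$.

The lower right entry of $Q^{r-1}$ is $f_r$. By Lemma \ref{lem:entry}
it is the value of a program of cost $a = 3r$. So every prime divisor
$p$ of $f_r$ which is larger than
\[
m = 3r + 5 + \binom{3r}{2}
\]
has an exceptional block of weight $15r + 10$. Here are some cases in
which $f_r$ is itself prime. The last column gives the weight obtained
from the same torsion when $\Phi$ is taken to be empty.
\[
\begin{array}{r|r|r|r|r}
r & p = f_r & m & \text{weight} & \binom{3r+5}{2} \\
\hline
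17 & 1597 & 1331 & 265 & 1540 \\
23 & 28657 & 2420 & 355 & 2701 \\
29 & 514229 & 3833 & 445 & 4186 \\
43 & 433494437 & 8390 & 655 & 8911
\end{array}
\]
In each case the block is the one containing $\lambda_{x_a}$. In the
last two rows we have $(3r+5)m < p$, so that these blocks also satisfy
James's original condition $n < p^2$.

\end{document}
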